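\documentclass[12pt,fleqn]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{definition}{Definition}[section]
\newcommand{\ok}{\rule{4pt}{6pt}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\hh}{\mathfrak{h}}

\begin{document}

\begin{center}
\Large Conditional multiplicity at the honest times of a L\'evy filtration
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
Abstract
\end{center}
{\itshape
An honest time $L$ carries two $\sigma$-algebras: the information $\cF_L$ available at $L$, and the information $\cF_{L+}$ available immediately afterwards. In a Brownian filtration they differ by at most one event. This is Barlow's conjecture, whose known proof does not survive the presence of jumps. We prove the same statement in every filtration generated by Brownian motions and a Poisson random measure, and we show that the bound is attained without any Brownian part. We also prove that every semimartingale local time in such a filtration is singular with respect to Lebesgue measure. Consequently, the sticky equation driven by a L\'evy process has no strong solution, and the continuous-exit harmonic measures of a L\'evy process have no triple points.
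}

\bigskip

\textbf{Key words.} Honest time, conditional multiplicity, Barlow's conjecture, enlargement of filtrations, Hellinger process, L\'evy process, sticky boundary, harmonic measure.

\textbf{MSC class.} 60G07, 60G44, 60G51, 60H10.

\section{Introduction}

An honest time $L$ is a last exit time of an adapted process. What happens just after $L$ need not be determined by what has happened up to $L$. When a Brownian motion leaves the origin for the last time before time $1$, it chooses a sign. When Walsh's process does so, it chooses one of $n$ rays. Barlow, Pitman and Yor \cite{BPY} proposed the largest possible number of such choices as an invariant of a filtration, and Barlow conjectured that it is two for Brownian motion. After Tsirelson's proof \cite{Ts} that Walsh's filtration is not Brownian, the conjecture was established by Barlow, \'Emery, Knight, Song and Yor \cite{BEKSY}. The question makes sense for every noise. To our knowledge it has remained unanswered for noises with infinitely many jumps, and our aim is to answer it.

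Specifically, let $\FF$ be generated by at most countably many Brownian motions and a Poisson random measure with an arbitrary $\sigma$-finite characteristic measure. We prove that (1) for every honest time, $\cF_{L+}$ is generated by $\cF_L$ and one event (cf.\ Theorem \ref{mult}); (2) the local times of all semimartingales are singular with respect to Lebesgue measure (cf.\ Theorem \ref{sing}); (3) the extra event in (1) can be needed in a purely discontinuous filtration, for instance that of a stable process (cf.\ Theorem \ref{sharp}). Statements (1) and (2) pass to immersed filtrations and to equivalent probabilities.

The obstacle created by the jumps is easy to locate. Tsirelson compares two copies of the noise with correlation $\rho<1$. Gaussian hypercontractivity shows that the two copies of a random variable with a diffuse law are almost surely different, and the rest of the argument depends on this fact. For a Poisson process it is false: the first jump times of the two copies coincide with probability $\rho/(2-\rho)$. Nor can one reveal the jumps in advance and apply the Brownian theorem, because this changes $\cF_L$.

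Our way around the obstacle has a parallel in Song's work on viable expansions of a filtration \cite{Song, Song2}. There, the martingale representation property gives a finite conditional multiplicity at jump times. The passage to a larger filtration is then treated as a local change of probability, which multiplies the jump probabilities by a factor $1+\varphi\Delta N$, and the viability of the expansion is read from the size of this factor. A factor of the same form appears in the expansion by $L$, in the regime opposite to viability. If $L$ avoids the stopping times, the accumulated size of the factor is infinite on every interval $(L,t]$ (cf.\ Lemma \ref{explode}). Two correlated copies can share the time $L$ only at a cost exponential in this size. They therefore never share it (cf.\ Theorem \ref{sep}), although they share many other diffuse random times. We measure the size by a Hellinger process \cite[Chapter IV]{JS} instead of the sum over observed jumps used in \cite{Song}, because we must also count the jumps that the conditioning suppresses.

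The comparison of two copies, and the way in which it excludes three choices, are due to \cite{Ts, BEKSY}; see also \cite{DM}. Its use against stickiness is due to Warren \cite{Wa}, who treated sticky Brownian motion. Our inequality for the square root of a martingale is modelled on Neveu's proof of hypercontractivity \cite{Ne}. The failure of viability just after an honest time is well known; see \cite{FJS}. For particular random times of L\'evy processes, zero-one laws were studied by Millar \cite{Mi}. What is new here is the separation theorem for jump noises, together with its consequences. Section \ref{appl} gives two of them: a jump version of Chitashvili's theorem \cite{Ch} on the sticky equation, and a jump version of Tsirelson's solution of Bishop's triple point problem \cite{Bi}.

\section{Notations and vocabulary}

We use the general theory of processes as presented in \cite{HWY, JS, Pr}.

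\medskip
\textbf{Filtrations and random times}

Filtrations satisfy the usual conditions, and relations between random variables or $\sigma$-algebras hold modulo null sets. A random time is an $\cF_\infty$ measurable variable $L$ with values in $[0,\infty]$. Its graph is $[L]$. For an event $B$, the time $L_B$ equals $L$ on $B$ and $\infty$ elsewhere. We say that $L$ \emph{avoids the stopping times} if $\PP[L=T<\infty]=0$ for every stopping time $T$.

\medskip
\textbf{The projections}

Let $\zeta\geq0$ be bounded. The dual optional projection of $\zeta\ind_{[L,\infty)}$ is the adapted increasing process $k$ such that $\EE[\zeta K_L\ind_{\{L<\infty\}}]=\EE[\int K\,\dd k]$ for all optional $K\geq0$. It is continuous when $L$ avoids the stopping times.

\medskip
\textbf{The semimartingales}

The stochastic integral of $K$ with respect to $S$ is $K\centerdot S$, and $S^c$ is the continuous martingale part of $S$. The local time $\Lambda$ of $S$ at $0$ is continuous, increasing, and carried by $\{S_-=S=0\}$. We need two consequences of the Tanaka--Meyer and occupation formulas \cite[Chapter IV, Section 7]{Pr}. With $Z=S^+$,
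\begin{equation}\label{tanaka}
\ind_{\{Z_-=0\}}\centerdot Z=\sum_{0<s\leq\cdot}\ind_{\{Z_{s-}=0\}}Z_s+\tfrac12\Lambda,
\qquad
\ind_{\{S_-=0\}}\centerdot S^c=0.
\end{equation}

\section{Three basic notions}

\subsection{Honest times}

A random time $L$ is \emph{honest} if, for every $t$, it coincides on $\{L<t\}$ with an $\cF_t$ measurable variable. Then every $L_B$, $B\in\cF_\infty$, is honest too. We consider two $\sigma$-algebras on $\{L<\infty\}$. The first, $\cF_L$, is generated by the variables $K_L$ with $K$ optional. The second, $\cF_{L+}$, consists of the events which, for every $t$, coincide on $\{L<t\}$ with an event of $\cF_t$. It contains $\cF_L$. It is also the $\sigma$-algebra generated by the $K_L$ with $K$ progressive, which is the definition used in \cite{BEKSY}.

\begin{Lemma}\label{basic}
Let $L$ be honest.
\begin{enumerate}
\item For every $\cF_{L+}$ measurable variable $\eta$ there is a predictable process $J$ such that $J_t=\eta$ for all $t>L$. In particular, there is a predictable $\gamma$ with $\gamma_t=L$ for all $t>L$.
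\item There are stopping times $T_n$ such that, with $\Theta=\bigcup_n\{L=T_n<\infty\}$, the time $L_{\Theta^c}$ avoids the stopping times. We have $\Theta\in\cF_L$, and $\cF_{L+}$ and $\cF_L$ have the same trace on $\Theta$.
\end{enumerate}
\end{Lemma}

\textbf{Proof.} Choose $\cF_s$ measurable variables $\eta_s$ equal to $\eta$ on $\{L<s\}$, and put
$$
J_t=\liminf_n\sum_{k\geq0}\eta_{k2^{-n}}\ind_{(k2^{-n},(k+1)2^{-n}]}(t).
$$
This proves 1. For 2, choose the sequence $(T_n)$ so that $\PP[\Theta]$ is maximal. Then $L_{\Theta^c}$ avoids the stopping times, and $\Theta\in\cF_L$ because each $[T_n]$ is optional. The process $(\liminf_kJ_{T_n+1/k})\ind_{[T_n]}$ is optional, and its value at $L$ is $\eta$ on $\{L=T_n<\infty\}$. \ok

\begin{Lemma}\label{azema}
Let $L$ be honest and avoid the stopping times. Let $X_t=\PP[L\leq t|\cF_t]$, and let $\ell$ be the dual optional projection of $\ind_{[L,\infty)}$. Then $X=M+\ell$ with $M$ a square integrable martingale. On $\{L<\infty\}$ we have $X_L=0$, and $X_t>0$, $X_{t-}>0$ for all $t>L$.
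\end{Lemma}

\textbf{Proof.} The first assertion is the Doob--Meyer decomposition of a bounded submartingale. For an honest time, the optional projection of $\ind_{[0,L]}$ takes the value $1$ at $L$ on $\{L<\infty\}$ \cite[Proposition (5,1)]{Je}. By avoidance this projection is $1-X$. Finally, for $t\geq r$, $X_t$ dominates the nonnegative martingale $\PP[L\leq r|\cF_t]$. On $\{L\leq r\}$ this martingale tends to $1$, so neither it nor its left limit vanishes. Let $r$ run over the rationals. \ok

\subsection{Immersion}

A filtration $\FF$ is \emph{immersed} in a larger filtration $\GG$ if every $\FF$ martingale is a $\GG$ martingale.

\begin{Lemma}\label{imm}
Let $\FF$ be immersed in $\GG$, and let the $\cF_\infty$ measurable time $L$ avoid the $\FF$ stopping times. Then $L$ avoids the $\GG$ stopping times. For bounded $\cF_\infty$ measurable $\zeta\geq0$, the process $\zeta\ind_{[L,\infty)}$ has the same dual optional projection in both filtrations.
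\end{Lemma}

\textbf{Proof.} By the monotone class theorem, a bounded $\cF_\infty\otimes\mathcal B(\RR_+)$ measurable process has the same optional projection in $\FF$ and in $\GG$. Applied to $\ind_{[L]}$, this gives the first assertion. Let $k$ be the dual optional projection of $\zeta\ind_{[L,\infty)}$ in $\FF$. It is continuous, and it differs from the optional projection by a martingale of $\FF$, hence of $\GG$. So $k$ is the dual predictable projection in $\GG$. The dual optional projection in $\GG$ is continuous, hence predictable, and therefore equals $k$. \ok

\subsection{L\'evy filtrations and their correlated copies}\label{levy}

A \emph{L\'evy filtration} is generated by three independent objects: an initial $\sigma$-algebra $\cF_0$, a finite or countable family $W$ of independent Brownian motions, and a Poisson random measure $\mu$ on $(0,\infty)\times\mathtt E$ with intensity $\dd t\,\nu(\dd x)$. Here $\nu$ is a $\sigma$-finite measure on a standard Borel space $\mathtt E$. Any of the three objects may be absent. The filtration of a L\'evy process is an example. With $\widetilde\mu$ the compensated measure, every square integrable martingale has a representation (cf.\ \cite[Section III.4]{JS})
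$$
Y_t=Y_0+\int_0^t\beta_s\cdot\dd W_s+\int_0^t\!\int_{\mathtt E}U_s(x)\,\widetilde\mu(\dd s,\dd x).
$$
We call $(\beta,U)$ the \emph{coefficients} of $Y$. If $Y\geq0$, then $U\geq-Y_-$ almost everywhere for $\PP\otimes\dd t\otimes\nu$, since this inequality holds at the atoms of $\mu$.

Fix $\rho\in[0,1)$. Take, independently of each other and of $\cF_0$, two families $W,W^\circ$ of Brownian motions and three Poisson measures $\mu_0,\mu_1,\mu_2$ with characteristic measures $\rho\nu$, $(1-\rho)\nu$, $(1-\rho)\nu$. Put
$$
W'=\rho W+\sqrt{1-\rho^2}\,W^\circ,\qquad \mu=\mu_0+\mu_1,\qquad \mu'=\mu_0+\mu_2 .
$$
Both $(\cF_0,W,\mu)$ and $(\cF_0,W',\mu')$ have the original law, and the pair is exchangeable. Thus every variable or process of the L\'evy filtration has two copies. We keep its name for the first copy and add a prime for the second. The \emph{joint filtration} $\GG$ is generated by all the above objects. Both copies of the L\'evy filtration are immersed in $\GG$, by the representation property. If $Y$ has coefficients $(\beta,U)$, then
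\begin{equation}\label{bracket}
\dd\langle Y,Y'\rangle=\rho\Big(\beta\cdot\beta'+\int UU'\,\dd\nu\Big)\dd t .
\end{equation}
For every square integrable $\zeta$,
\begin{equation}\label{cont}
\EE[(\zeta-\zeta')^2]\longrightarrow0\quad\mbox{as }\rho\uparrow1 .
\end{equation}
This is clear when $\zeta$ is a bounded $\cF_0$ measurable variable times a bounded continuous function of finitely many values of $W$ and of $\mu$ on sets of finite intensity. Such variables are total in $\mathbf L^2$, and $\zeta\mapsto\zeta'$ is an isometry.

\section{Main results}

\subsection{Filtrations driven by a L\'evy noise}

\begin{definition}\label{driven}
A filtration is \textbf{driven by a L\'evy noise} if, under some equivalent probability, it is immersed in a L\'evy filtration, possibly defined on an extension of the probability space.
\end{definition}

This covers the filtration of a strong solution of an equation driven by $(W,\mu)$, provided that the solution is Markov with respect to the filtration of the noise. Some restriction is necessary in what follows. Walsh's process violates Theorem \ref{mult}, and sticky Brownian motion violates Theorem \ref{sing}.

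\subsection{The theorems}

\begin{Thm}\label{sep}
In a L\'evy filtration, let $L$ be an honest time which avoids the stopping times. Then $\PP[L=L'<\infty]=0$ for every $\rho\in[0,1)$.
\end{Thm}

\begin{Thm}\label{mult}
Let $\FF$ be driven by a L\'evy noise, and let $L$ be an honest time. For any three disjoint events $A_1,A_2,A_3\in\cF_{L+}$,
\begin{equation}\label{three}
\PP[A_1|\cF_L]\,\PP[A_2|\cF_L]\,\PP[A_3|\cF_L]=0\quad\mbox{on }\{L<\infty\}.
\end{equation}
Moreover, there is an event $A$ such that $\cF_{L+}=\cF_L\vee\sigma(A)$.
\end{Thm}

\begin{Thm}\label{sing}
Let $\FF$ be driven by a L\'evy noise.
\begin{enumerate}
\item If $L$ is honest and avoids the stopping times, then $[L]$ is contained in a predictable set whose sections almost surely have Lebesgue measure zero.
\item The local time of a semimartingale at a given level defines a random measure which is almost surely singular with respect to Lebesgue measure.
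\end{enumerate}
\end{Thm}

\begin{Thm}\label{sharp}
The filtration of a Poisson random measure whose characteristic measure is infinite and diffuse has an honest time $L$ with $\cF_{L+}\neq\cF_L$.
\end{Thm}

\section{The expansion by an honest time as a change of probability}\label{change}

In Sections \ref{change} to \ref{separation}, $\FF$ is a L\'evy filtration and $L$ is an honest time which avoids the stopping times. We use $X$ and $M$ from Lemma \ref{azema}, and $(\beta,U)$ denotes the coefficients of $M$.

Let $I=(b-2^{-n},b]$ be a dyadic interval in $(0,\infty)$. An observer who learns at time $b$ that $L\in I$ works under the probability whose density process is proportional to
$$
Y^I_t=\PP[L\in I|\cF_t],\qquad t\geq b .
$$
The next lemma says that the local effect of this change does not depend on $I$.

\begin{Lemma}\label{local}
On the event $\{L\in I\}$ we have $Y^I=X$ on $[b,\infty)$, and the coefficients of $Y^I$ on $(b,\infty)$ are $(\beta,U)$.
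\end{Lemma}

\textbf{Proof.} With $\gamma$ from Lemma \ref{basic}, let $\mathtt B$ be the predictable set $\{\gamma\in I\}\cap(b,\infty)$. On $(b,\infty)$,
$$
\ind_{\{L\in I\}}=\ind_{\mathtt B}\ind_{(L,\infty)} .
$$
The optional and predictable projections of $\ind_{(L,\infty)}$ are $X$ and $X_-$, because $L$ avoids the stopping times. Hence, on $(b,\infty)$,
$$
Y^I=\ind_{\mathtt B}X,\qquad Y^I_-=\ind_{\mathtt B}X_-,\qquad \Delta Y^I=\ind_{\mathtt B}\Delta M .
$$
So $Y^I-Y^I_b$ and $\ind_{\mathtt B}\centerdot M$ have the same jumps. They also have the same continuous part. To see this, apply the second formula of (\ref{tanaka}) to $X-Y^I$, whose left limit vanishes on $\mathtt B$, and to $Y^I$, whose left limit vanishes off $\mathtt B$. Therefore $Y^I-Y^I_b=\ind_{\mathtt B}\centerdot M$. On $\{L\in I\}$ the set $\mathtt B$ is the whole of $(b,\infty)$, and the equality at time $b$ follows by right continuity. \ok

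\medskip
By Girsanov's theorem, the observer sees $W$ with drift $\beta/X_-$, and sees the jump intensity multiplied by $1+U/X_-$. This is the classical formula after an honest time \cite{Ba, Je}. In the notation of \cite{Song}, the drift operator has the factors $\varphi=1/X_-$ and $N=M$. To measure the size of the change we put, for $y>0$ and $U\geq-y$,
$$
\hh(y,\beta,U)=\frac{|\beta|^2}{4y^2}+\int_{\mathtt E}\Big(\sqrt{1+U(x)/y}-1\Big)^2\nu(\dd x),
$$
and we define
$$
h=\hh(X_-,\beta,U)\ind_{\{X_->0\}} .
$$
The function $\hh$ is nonincreasing in $y$. For $\varepsilon>0$, let $k^{I,\varepsilon}$ be the value of $\hh$ at $Y^I_-+\varepsilon$ and the coefficients of $Y^I$. By Lemma \ref{local} and monotone convergence,
\begin{equation}\label{mono}
k^{I,\varepsilon}_t\uparrow h_t\quad\mbox{as $\varepsilon\downarrow0$, for almost every $t>b$, on }\{L\in I\}.
\end{equation}

\section{Two inequalities for the square root of a martingale}

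The first inequality says that a large change of probability is seldom realized in both copies. The second says that a small change seldom multiplies the density by four.

\begin{Lemma}\label{root}
Let $Y$ be a bounded martingale on $[b,\infty)$ which is bounded below by a positive constant. Let $(\beta^Y,U^Y)$ be its coefficients, and let $k=\hh(Y_-,\beta^Y,U^Y)$.
\begin{enumerate}
\item For $\rho\in[0,1)$ and $c=(1-\rho)/2$,
$$
\EE\Big[\sqrt{Y_\infty Y'_\infty}\,\exp\Big(c\int_b^\infty k_t\,\dd t\Big)\Big]\leq\EE[Y_b].
$$
\item For $\delta>0$, let $F$ be the event that some $t\geq b$ satisfies $Y_t\geq4Y_b$ and $\int_b^tk_s\,\dd s\leq\delta$. Then $\EE[Y_\infty\ind_F]\leq8\delta\,\EE[Y_b]$.
\end{enumerate}
\end{Lemma}

\textbf{Proof.} Put $v=\beta^Y/(2Y_-)$ and $a=\sqrt{1+U^Y/Y_-}-1$, so that $k=|v|^2+\int a^2\dd\nu$. Note that $a-U^Y/(2Y_-)=-a^2/2$. It\^o's formula gives
\begin{equation}\label{ito}
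\dd\sqrt{Y}=\sqrt{Y_-}\Big(v\cdot\dd W+\int a\,\widetilde\mu(\dd t,\dd x)-\tfrac12k\,\dd t\Big).
\end{equation}
The martingale part is square integrable, since $|a|\leq|U^Y|/Y_-$.

1. Let $S=\sqrt{YY'}$. By (\ref{ito}), (\ref{bracket}) and integration by parts, the drift of $S$ in the joint filtration is $S_-\,\dd t$ multiplied by
$$
-\tfrac12(k+k')+\rho\Big(v\cdot v'+\int aa'\,\dd\nu\Big)\leq-\tfrac{1-\rho}2(k+k')\leq-ck .
$$
Hence $S_t\exp(c\int_b^tk_s\,\dd s)$ is a nonnegative supermartingale. Its expectation at time $b$ is at most $\EE[Y_b]$, by the Cauchy--Schwarz inequality. Fatou's lemma concludes.

2. Let $\tau_1=\inf\{t\geq b:\int_b^tk_s\,\dd s>\delta\}$, $\tau_2=\inf\{t\geq b:Y_t\geq4Y_b\}$ and $\tau=\tau_1\wedge\tau_2$. Then $F=\{\tau_2\leq\tau_1,\tau_2<\infty\}\in\cF_\tau$. On $(b,\tau]$ we have $\sqrt{Y_-}\leq2\sqrt{Y_b}$. So (\ref{ito}) gives $\EE[\sqrt{Y_\tau}|\cF_b]\geq(1-\delta)\sqrt{Y_b}$, and
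$$
\EE\big[(\sqrt{Y_\tau}-\sqrt{Y_b})^2\big]=2\EE[Y_b]-2\EE\big[\sqrt{Y_bY_\tau}\big]\leq2\delta\,\EE[Y_b].
$$
On $F$ we have $Y_\tau\leq4(\sqrt{Y_\tau}-\sqrt{Y_b})^2$. Thus $\EE[Y_\infty\ind_F]=\EE[Y_\tau\ind_F]\leq8\delta\,\EE[Y_b]$. \ok

\section{Separation of the two copies}\label{separation}

On $\{L<\infty\}$, let $b_n$ be the smallest multiple of $2^{-n}$ which is not less than $L$. Then $b_n\downarrow L$. Note that $L>0$ by avoidance.

\subsection{Explosion of the size}

\begin{Lemma}\label{explode}
Almost surely on $\{L<\infty\}$, we have $\int_L^th_s\,\dd s=\infty$ for all $t>L$.
\end{Lemma}

\textbf{Proof.} Fix $\delta>0$, and let
$$
F_n=\{L<\infty\}\cap\Big\{\exists\,t>b_n:\ X_t>4X_{b_n},\ \int_{b_n}^th_s\,\dd s\leq\delta\Big\}.
$$
Let $I$ be a dyadic interval of order $n$. By Lemma \ref{local} and (\ref{mono}), at almost every point of $F_n\cap\{L\in I\}$, the event $F$ of Lemma \ref{root} for the martingale $Y^I+\varepsilon$ occurs for all small $\varepsilon$. Since $Y^I_\infty=\ind_{\{L\in I\}}$, that lemma and Fatou's lemma give
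$$
\PP[F_n\cap\{L\in I\}]\leq8\delta\,\PP[L\in I].
$$
Summing over $I$, we obtain $\PP[F_n]\leq8\delta$.

Let $G$ be the event that $L<\infty$ and $\int_L^th_s\,\dd s<\infty$ for some $t>L$. On $G$ we can choose $t>L$ with $\int_L^th_s\,\dd s\leq\delta$. By Lemma \ref{azema}, $X_t>0$ and $X_{b_n}\to X_L=0$. Hence $G\subset\liminf_nF_n$, and $\PP[G]\leq8\delta$. As $\delta$ is arbitrary, $\PP[G]=0$. \ok

\subsection{Proof of Theorem \ref{sep}}

Apply the first part of Lemma \ref{root} to $Y^I+\varepsilon$, and let $\varepsilon\downarrow0$. By (\ref{mono}),
$$
\EE\Big[\ind_{\{L\in I\}}\ind_{\{L'\in I\}}\exp\Big(c\int_b^\infty h_t\,\dd t\Big)\Big]\leq\PP[L\in I].
$$
Summing over the dyadic intervals of order $n$, we obtain
$$
\EE\Big[\ind_{\{L=L'<\infty\}}\exp\Big(c\int_{b_n}^\infty h_t\,\dd t\Big)\Big]\leq1 .
$$
By Lemma \ref{explode}, the exponential increases to infinity with $n$ on $\{L<\infty\}$. Hence $\PP[L=L'<\infty]=0$. \ok

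\section{Proof of Theorems \ref{mult} and \ref{sing}}

The conclusions of both theorems depend on $\PP$ only through its null sets. For (\ref{three}), this is because $\{\PP[A_i|\cF_L]>0\}$ is the smallest event of $\cF_L$ containing $A_i$. We therefore assume that $\FF$ is immersed in a L\'evy filtration, and we form the two copies of the latter. Then $\FF$ and $\FF'$ are immersed in the joint filtration $\GG$. An honest time of $\FF$ is honest in the L\'evy filtration. By Lemma \ref{imm}, Theorem \ref{sep} applies to every honest time of $\FF$ which avoids the $\FF$ stopping times.

\medskip
\textbf{Proof of Theorem \ref{mult}}

\textbf{Three events.} Formula (\ref{three}) holds on the set $\Theta$ of Lemma \ref{basic}. Replacing $L$ by $L_{\Theta^c}$, we assume that $L$ avoids the stopping times. Put $p_i=\PP[A_i|\cF_L]$ on $\{L<\infty\}$ and $p_i=0$ elsewhere, and let
$$
p=\min_ip_i,\qquad w=\sum_{i=1}^3\frac p{p_i}\ind_{A_i}\in[0,1],\qquad \eta=\sum_{i=1}^3i\,\ind_{A_i},\qquad\pi=\EE[p].
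$$
For $K\geq0$ optional in $\FF$, we have $\EE[w\ind_{A_i}K_L]=\EE[pK_L\ind_{\{L<\infty\}}]$. So the three processes $w\ind_{A_i}\ind_{[L,\infty)}$ have one and the same dual optional projection $k$, with $\EE[k_\infty]=\pi$. By Lemma \ref{imm}, it is also their dual optional projection in $\GG$. Note that $\EE[w]=3\pi$.

Let $J$ be a predictable process equal to $\eta$ on $(L,\infty)$. On $\{L'<L<\infty\}$ we have $\eta'=J'_L$. Hence
$$
\EE\big[w\ind_{\{\eta=\eta',\,L'<L\}}\big]\leq\sum_{i=1}^3\EE\big[w\ind_{A_i}\ind_{\{J'_L=i\}}\big]=\EE\Big[\int\sum_{i=1}^3\ind_{\{J'=i\}}\,\dd k\Big]\leq\pi .
$$
By exchangeability, $\EE[w'\ind_{\{\eta=\eta',\,L<L'\}}]\leq\pi$ as well. Since $w=0$ on $\{L=\infty\}$,
$$
3\pi\leq2\pi+\PP[L=L'<\infty]+\PP[\eta\neq\eta']+\EE[|w-w'|].
$$
The first probability is zero by Theorem \ref{sep}. The last two terms tend to zero as $\rho\uparrow1$, by (\ref{cont}). Thus $\pi=0$, which is (\ref{three}).

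\textbf{One generating event.} We return to a general honest time and work on $\{L<\infty\}$. For $B\in\cF_{L+}$, let $\mathtt S(B)=\{0<\PP[B|\cF_L]<1\}$. Choose a sequence $(B_n)$ for which $\bigcup_n\mathtt S(B_n)$ has maximal probability. Let $A$ coincide with $B_n$ on $\mathtt S(B_n)\setminus\bigcup_{m<n}\mathtt S(B_m)$, and be empty elsewhere. Then $\mathtt S(B)\subset\mathtt S(A)$ for every $B\in\cF_{L+}$.

Fix such a $B$. Off $\mathtt S(A)$, it coincides with $\{\PP[B|\cF_L]=1\}$. On $\mathtt S(A)$, apply (\ref{three}) to the triples $(A\cap B,A\setminus B,A^c)$ and $(A^c\cap B,A^c\setminus B,A)$. We find that $B$ coincides there with
$$
\big(A\cap\{\PP[A\cap B|\cF_L]>0\}\big)\cup\big(A^c\cap\{\PP[A^c\cap B|\cF_L]>0\}\big).
$$
Hence $B\in\cF_L\vee\sigma(A)$. \ok

\medskip
\textbf{Proof of Theorem \ref{sing}}

\textbf{Honest times.} Take the Lebesgue decomposition of $\PP\otimes\dd\ell$ with respect to $\PP\otimes\dd t$ on the predictable $\sigma$-algebra. It gives a predictable set $\mathtt D$, negligible for $\PP\otimes\dd t$, and a predictable process $\theta\geq0$ such that $\ind_{\mathtt D^c}\,\dd\ell=\theta\,\dd t$. We replace $L$ by its restriction to $\{L\notin\mathtt D\}$. The new time is honest, it avoids the stopping times, and its dual optional projection is $\int\theta\,\dd t$. We must show that it is almost surely infinite.

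Let $X$ be associated with this time by Lemma \ref{azema}. Since $X_L=0$, we have $\EE[\int\ind_{\{X_t>0\}}\theta_t\,\dd t]=0$. Since $X'>0$ on $(L',\infty)$, Lemma \ref{imm} gives
$$
\PP[L'<L<\infty]\leq\EE\Big[\int\ind_{\{X'_t>0\}}\theta_t\,\dd t\Big]=\int\EE\big[\theta_t(\ind_{\{X'_t>0\}}-\ind_{\{X_t>0\}})\big]\dd t .
$$
The right side tends to zero as $\rho\uparrow1$, by (\ref{cont}) and dominated convergence. By exchangeability, so does $\PP[L<L'<\infty]$. By (\ref{cont}), so does $\PP[L<\infty,L'=\infty]$. Together with Theorem \ref{sep}, this yields $\PP[L<\infty]=0$.

\textbf{Local times.} Let $\Lambda$ be the local time at $0$ of a semimartingale $S$, and let $Z=S^+$. Put
$$
g_t=\sup\{s<t:Z_s=0\}\quad(\sup\emptyset=0),\qquad d_t=\inf\{s>t:Z_s=0\}.
$$
By right continuity, $Z_{d_t}=0$ when $d_t<\infty$. For bounded predictable $K$ with $K_0=0$, the process $K_g$ is predictable, and we have the balayage formula
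\begin{equation}\label{bal}
K_gZ=K_g\centerdot Z .
\end{equation}
Indeed, for $K=\ind_{(T,\infty)}$ with $T$ a stopping time, $K_g=\ind_{(d_T,\infty)}$ and the formula is immediate. The monotone class theorem gives the general case.

For rational $r>0$, the restriction of $g_r$ to $\{Z_r>0,g_r>0\}$ is honest. Apply Lemma \ref{basic} and the first part of the theorem to all these times. We obtain a predictable set $\mathtt D$ with Lebesgue null sections, and stopping times $T_n$ with disjoint graphs, such that
\begin{equation}\label{cover}
Z_t>0\ \mbox{ and }\ g_t>0\quad\Longrightarrow\quad g_t\in\mathtt D\ \mbox{ or }\ g_t=T_n\mbox{ for some }n .
\end{equation}
Here we have used that, if $Z_t>0$, then $g_t=g_r$ and $Z_r>0$ for all $r$ slightly larger than $t$. After a restriction, we may assume that each finite $T_n$ is a zero of $Z$ or a limit from the left of zeros of $Z$. The intervals $[T_n,d_{T_n})$ are then disjoint, and so are the intervals $(T_n,d_{T_n}]$. Let $\mathtt C$ be the union of the latter, which is a predictable set.

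Take $K=\ind_{(0,\infty)\setminus\mathtt D}$ and $Y=K_gZ$. By (\ref{bal}), $Y$ is a nonnegative semimartingale. By (\ref{cover}), it vanishes outside the intervals $[T_n,d_{T_n})$. Since $Y$ vanishes at $d_{T_n}$,
$$
Y\ind_{[T_n,d_{T_n})}=Y_{T_n}\ind_{[T_n,\infty)}+\ind_{(T_n,d_{T_n}]}\centerdot Y .
$$
Summing over $n$, with dominated convergence for the stochastic integrals, we obtain
$$
\ind_{\mathtt C^c}\centerdot Y=\sum_nY_{T_n}\ind_{[T_n,\infty)} .
$$
This is a purely discontinuous increasing process. The same is therefore true of $\ind_{\{Z_-=0\}}\ind_{\mathtt C^c}\centerdot Y$. But by (\ref{bal}) and (\ref{tanaka}), the continuous part of the latter is $\frac12\ind_{\mathtt C^c}K_g\centerdot\Lambda$, which must vanish. The measure $\dd\Lambda$ is diffuse and carried by the zeros of $Z$. All but countably many of these zeros $s$ satisfy $s\notin\mathtt C$ and $g_s=s$. Hence $K\centerdot\Lambda=0$, that is, $\dd\Lambda$ is carried by $\mathtt D$. \ok

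\section{The theorems in applications}\label{appl}

\subsection{The sticky equation}

Let $\xi$ be a real L\'evy process started at $0$, and let $z\geq0$, $\kappa>0$. Consider the equation
\begin{equation}\label{sticky}
Z_t=z+\int_0^t\ind_{\{Z_{s-}>0\}}\,\dd\xi_s+\kappa\int_0^t\ind_{\{Z_s=0\}}\,\dd s,\qquad Z\geq0 .
\end{equation}
For Brownian $\xi$, Chitashvili \cite{Ch} proved that there is no strong solution, and Warren \cite{Wa} proved that additional Brownian motions do not help. When $\xi$ has unbounded variation and no negative jumps, the corresponding sticky process was constructed by a time change in \cite{RU}. The Brownian obstruction extends to all these processes.

\begin{Cor}
Let $\FF$ be driven by a L\'evy noise, and let $\xi$ be a L\'evy process with respect to $\FF$ which is not nondecreasing. Then (\ref{sticky}) has no $\FF$ adapted solution. In particular, it has no strong solution.
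\end{Cor}

\textbf{Proof.} By (\ref{tanaka}), the local time of a solution at $0$ is $2\kappa\int\ind_{\{Z_s=0\}}\dd s$. It is singular by Theorem \ref{sing}, so it vanishes. Then $\ind_{\{Z_-=0\}}\centerdot\xi=0$, and $Z=z+\xi$. This process becomes negative with positive probability. \ok

\subsection{Triple points}

Let $\xi$ be any L\'evy process in $\RR^d$ whose initial law has a strictly positive density. Let $O_1,O_2,O_3$ be disjoint open sets, with exit times $\tau_1,\tau_2,\tau_3$. A process which leaves a set by a jump may land anywhere, so the relevant harmonic measures are those of continuous exit:
$$
\omega_i(\dd y)=\PP[\xi_0\in O_i,\ \tau_i<\infty,\ \xi_{\tau_i-}=\xi_{\tau_i}\in\dd y].
$$
For Brownian motion, the following statement is the theorem of \cite{Ts}.

\begin{Cor}
We have $\omega_1\wedge\omega_2\wedge\omega_3=0$.
\end{Cor}

\textbf{Proof.} Put $\tau=\tau_i$ on $\{\xi_0\in O_i\}$, and $\tau=\infty$ if $\xi_0$ is in none of the three sets. Let $m_i$ be the law of $(\tau,\xi_\tau)$ on the event $\{\xi_0\in O_i,\tau<\infty,\Delta_\tau\xi=0\}$, and let $m=m_1+m_2+m_3$.

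Fix $t>0$ and reverse time: $\widehat\xi_s=\xi_{(t-s)-}$ for $0\leq s\leq t$. By duality with respect to Lebesgue measure \cite[Section II.1]{Be}, the law of $\widehat\xi$ is equivalent to that of the dual L\'evy process with a strictly positive initial density. So its filtration $\FF$, taken constant after $t$, is driven by a L\'evy noise. Let
$$
A_i=\{\xi_0\in O_i,\ \tau<t,\ \Delta_\tau\xi=0\},
$$
and let $L=t-\tau$ on $\bigcup_iA_i$ and $L=\infty$ elsewhere. For $r\leq t$, on $\{L<r\}$, the index $i$ is determined by the condition $\widehat\xi_{r-}\in O_i$, and then $L=\sup\{s\leq r:\widehat\xi_{s-}\notin O_i\}$. Hence $L$ is honest and $A_i\in\cF_{L+}$.

The optional $\sigma$-algebra of $\FF$ is generated by predictable processes and martingales, and the martingales jump only when $\widehat\xi$ does. Since $\widehat\xi$ is continuous at $L$, the $\sigma$-algebra $\cF_L$ is generated by the values at $L$ of predictable processes. It is therefore contained in the $\sigma$-algebra generated by $\tau$ and $(\xi_{\tau+u})_{u\geq0}$, and $(\tau,\xi_\tau)=(t-L,\widehat\xi_{L-})$ is $\cF_L$ measurable. The strong Markov property at $\tau$ gives
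$$
\PP[A_i|\cF_L]=\frac{\dd m_i}{\dd m}(\tau,\xi_\tau)\quad\mbox{on }\{L<\infty\}.
$$
By Theorem \ref{mult}, and since $t$ is arbitrary, the product of these three densities vanishes $m$ almost everywhere. So no nonzero measure is absolutely continuous with respect to all three $m_i$.

It remains to remove the time variable. For $u>0$, restrict $m_i$ to times larger than $u$, and shift it by $-u$. By the Markov property at $u$, the result is the measure of continuous exit for an absolutely continuous initial measure on $O_i$. It is thus absolutely continuous with respect to $m_i$. Integrating over $u$, we obtain
$$
\dd s\;m_i\big((s,\infty)\times\dd y\big)\ll m_i(\dd s,\dd y).
$$
Disintegrate $m_i((s,\infty)\times\dd y)=f_i(s,y)\,\omega_i(\dd y)$. Since $\tau>0$, we have $f_i(s,y)\uparrow1$ as $s\downarrow0$, for $\omega_i$ almost every $y$. Suppose that $\omega=\omega_1\wedge\omega_2\wedge\omega_3$ is not zero. Then the restriction of $\dd s\,\omega(\dd y)$ to $\{f_1f_2f_3>0\}$ is nonzero and absolutely continuous with respect to each $m_i$, a contradiction. \ok

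\subsection{Az\'ema's martingale and the proof of Theorem \ref{sharp}}

An infinite diffuse $\sigma$-finite measure on a standard Borel space is isomorphic to Lebesgue measure on $\RR$, so we take $\nu(\dd u)=\dd u$. For $x\neq0$ put $\mathtt R(x)=\{u:0<u\,\mathrm{sgn}(x)<x^{-2}\}$, and put $\mathtt R(0)=\emptyset$. Consider the equation
\begin{equation}\label{eqV}
V_t=-\int_0^t\!\int_\RR V_{s-}\ind_{\mathtt R(V_{s-})}(u)\,\widetilde\mu(\dd s,\dd u),\qquad\int_0^\infty\ind_{\{V_s=0\}}\,\dd s=0 .
\end{equation}
A solution is a martingale with $\EE[V_t^2]=t$, and each of its jumps sends it to $0$. The proof of the next lemma adapts the local time method of Le Gall \cite{LG}. The use of independent noises on the two half-lines has a Brownian precedent in \cite{Pk}.

\begin{Lemma}\label{unique}
Two solutions of (\ref{eqV}) in the same filtration, with the same Poisson measure $\mu$, coincide.
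\end{Lemma}

\textbf{Proof.} Call them $V$ and $\overline V$. For almost every time, their left limits $x,y$ are both nonzero. In the pointwise estimates below we assume $|y|\leq|x|$, by symmetry, and we write
$$
r=\sqrt{x^2+y^2},\qquad e=|x-y|,\qquad q(x,y)=e/r^2 .
$$
If $xy>0$, both coordinates jump together at rate $x^{-2}$, and $y$ jumps alone at rate $y^{-2}-x^{-2}$. If $xy<0$, they jump separately, at rates $x^{-2}$ and $y^{-2}$. For a convex function $f$, we call $f(b)-f(a)-\nabla f(a)\cdot(b-a)\geq0$ the \emph{remainder} of a jump from $a$ to $b$.

Take first the Euclidean norm for $f$. The remainder of the jump from $(x,y)$ to $(x,0)$ is
$$
|x|-\frac{x^2}r=\frac{|x|\,y^2}{r(r+|x|)}\geq\frac{y^2}{3r}.
$$
Multiplied by its rate, it is at least $(x^2-y^2)/(3rx^2)\geq q/3$ if $xy>0$, and at least $1/(3r)\geq q/5$ if $xy<0$. It\^o's formula for $\sqrt{\varepsilon+x^2+y^2}$ and Fatou's lemma therefore give
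\begin{equation}\label{q}
\EE\Big[\int_0^tq(V_{s-},\overline V_{s-})\,\dd s\Big]\leq5\,\EE\Big[\sqrt{V_t^2+\overline V_t^2}\Big]\leq5\sqrt{2t}.
\end{equation}

Now let $D=V-\overline V$ and $f_\varepsilon(a)=\sqrt{\varepsilon+a^2}-\sqrt\varepsilon$. For each $u$, the map $x\mapsto x\ind_{\{u\notin\mathtt R(x)\}}$ is nondecreasing. So $D$ neither jumps from $0$ nor jumps across $0$. Consequently the remainder of $f_\varepsilon$ at each possible jump $\Delta$ of $D$ tends to zero with $\varepsilon$. Since $|f_\varepsilon'|\leq1$ and $f''_\varepsilon(a)\leq1/|a|$, this remainder is at most $4\min(|\Delta|,\Delta^2/e)$.

For $e>0$, the sum of $\min(|\Delta|,\Delta^2/e)$ over the possible jumps, weighted by their rates, is at most $10q$. Indeed, if $xy<0$, it is $2/e\leq2q$. If $xy>0$, the common jump contributes $e/x^2\leq2q$, and the jump of $y$ alone contributes at most
$$
\min\Big(\frac{2e}{|xy|},\frac2{|x|}\Big)\leq\frac{4e}{x^2}\leq8q ,
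$$
as one sees by separating the cases $|y|\geq|x|/2$ and $|y|<|x|/2$. By It\^o's formula, (\ref{q}) and dominated convergence, $\EE[|D_t|]=\lim_{\varepsilon\downarrow0}\EE[f_\varepsilon(D_t)]=0$. \ok

\medskip
\textbf{Proof of Theorem \ref{sharp}.}
Let $B$ be a Brownian motion, let $g_t$ be its last zero in $[0,t]$, and let $V_t=\mathrm{sgn}(B_t)\sqrt{2(t-g_t)}$ be Az\'ema's martingale. In its own filtration $\FF^V$, it is a purely discontinuous martingale which jumps to $0$ at rate $V_-^{-2}$ \cite{AY, Em}.

Mark each jump time $s$ of $V$ with a point chosen uniformly in $\mathtt R(V_{s-})$, using independent variables. Add those atoms $(s,u)$ of an independent Poisson measure for which $u\notin\mathtt R(V_{s-})$. Extend $\FF^V$ by revealing the marks and the new atoms as they occur. Then $\FF^V$ is immersed in the extended filtration. The resulting point measure $\mu$ has compensator $\dd s\,\dd u$, so it is a Poisson measure, and $V$ solves (\ref{eqV}).

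Weak existence and pathwise uniqueness imply that the solution is adapted to the driving noise. This is the Yamada--Watanabe theorem, in the general form of \cite{Ku}. By Lemma \ref{unique}, $V$ is therefore adapted to the filtration $\FF$ of $\mu$. Since $\FF$ lies between $\FF^V$ and the extended filtration, $\FF^V$ is immersed in $\FF$.

Take $L=g_1$ and $A=\{V_1>0\}$. The time $L$ is honest in $\FF^V$ and avoids its stopping times, and $A\in\cF^V_{L+}\subset\cF_{L+}$. The sign of the Brownian excursion starting at $L$ is independent of the past up to $L$. So $\ind_A\ind_{[L,\infty)}$ and $\ind_{A^c}\ind_{[L,\infty)}$ have the same dual optional projection in $\FF^V$. By Lemma \ref{imm}, the same holds in $\FF$. Thus $\PP[A|\cF_L]=1/2$, and $A\notin\cF_L$. \ok

\medskip
The proof also shows that the filtration of Az\'ema's martingale is driven by a L\'evy noise, so that Barlow's bound holds at all its honest times. If the two signs are replaced by three or more independent labels, Theorem \ref{mult} shows that the resulting filtration is not driven by any L\'evy noise. We have not determined whether the bound is attained for every infinite and purely atomic characteristic measure.

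\end{document}
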